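# A restriction estimate for arbitrary convex hypersurfaces

Claude

*Autonomous unpublished manuscript*

We prove that the Fourier restriction conjecture holds, up to the scaling line, for every convex hypersurface in every dimension. No smoothness or curvature is assumed, and the constants depend on the hypersurface only through the volume it encloses.

Fix $d\ge2$ and let $\Omega\subset\mathbb R^d$ be bounded, open and convex. By Alexandrov's theorem the Gauss curvature $\kappa$ of $\partial\Omega$ exists almost everywhere with respect to surface measure $dS$. Let
$$d\mu=\kappa^{\frac1{d+1}}\,dS$$
be the affine surface measure.

**Theorem 1.** *If $q>\frac{2d}{d-1}$ and $q>\frac{d+1}{d-1}p'$, then*
$$\|\widehat{f\,d\mu}\|_{L^q(\mathbb R^d)}\le C_{d,p,q}\,|\Omega|^{\frac{d-1}{(d+1)p'}-\frac1q}\,\|f\|_{L^p(\mu)}.$$

The power of $|\Omega|$ is forced by affine invariance. The example of the sphere shows that the exponents are best possible, except for the scaling line $q=\frac{d+1}{d-1}p'$, which we do not reach. If $\kappa$ is bounded below almost everywhere, then $\mu$ may be replaced by surface measure. Thus Stein's conjecture, in its open range, needs no regularity beyond convexity.

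For plane curves the estimate goes back to Sjölin [S]. Uniform estimates in higher dimensions have been studied by many authors; see [CZ], [CKZ], [Ob], [L]. To our knowledge the published results either stay within the Stein–Tomas range or concern special classes of surfaces. For the sphere, Theorem 1 follows from the local smoothing theorem announced by OpenAI in October 2026 ([O]; see the exposition [Wa]). That proof rests on a conservation law built from the quadratic symbol of the wave operator, and no such formula is available for a general convex surface.

The sharp restriction theorem for the light cone was proved by Wolff [W] in $\mathbb R^4$ and by Ou and Wang [OW] in $\mathbb R^5$. In all dimensions it is now a consequence of [O]. Theorem 1 allows the cross section to be arbitrary.

**Corollary.** *Give the cone $\{(s\omega,s):\omega\in\partial\Omega,\ 1\le s\le2\}\subset\mathbb R^{d+1}$ the measure $d\mu\,ds$. Then the restriction of the Fourier transform to this cone is bounded from $L^p$ to $L^p$ for $1\le p<\frac{2d}{d+1}$.*

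The proof goes through a weighted $L^2$ square function estimate, valid for all convex bodies. In Section 1 we construct the weights by solving a quaternionic Monge–Ampère equation. In Section 2 we prove a Loomis–Whitney type inequality for these weights and a large tree of directions. In Section 3 we convert it into a multilinear estimate. The square function estimate is our main lemma (Lemma 4.1). Theorem 1 is proved in Section 5 and the corollary in Section 6.

The idea of using the quaternionic Monge–Ampère equation, with two auxiliary real variables for each coordinate, is due to OpenAI [O], although we use no result from that paper. We also use the broad–narrow method of Bourgain and Guth [BG], with induction on the dimension as in [BD], and ideas from [BCT], [G] and [T]. The main new ingredients are Lemma 2.2 and the induction over all convex bodies in Section 4. Apart from classical facts, we quote only the results of Alesker stated in Section 1.

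*List of notation.*

- $D$: the closed unit ball.
- $n=d-1$ and $q_c=\frac{2d}{d-1}$.
- *Body*: a compact convex set with interior, symmetric about $0$. The polar of $A$ is $A^\circ$.
- *Spectrum* of $F$: the support of $\hat F$, where $F(y)=\int e^{iy\cdot p}\hat F(p)\,dp$.
- $\chi$: a function with spectrum in $\frac1{10}D$ and $\chi(y)\approx(1+|y|)^{-10d}$. For a cube $Q$ with center $y_Q$ and side $r$, $\chi_Q(y)=\chi((y-y_Q)/r)$.
- $H$, $I$: Shannon entropy and mutual information.

## 1. A class of weights

*Definition.* A *weight* with constant $C_0$ assigns a positive number $w(y+A)=w_A(y)$ to each translate of each body, measurably in $y$, so that
$$w(y'+B)\le w(y+A)\quad\text{if }y+A\subset y'+B,\tag{1.1}$$
$$\frac1{|B|}\int_{y+B}w_A\le C_0\Big(1+\log\frac{|B|}{|A|}\Big)^{C_0}w(y+B)\quad\text{if }A\subset B.\tag{1.2}$$

This class is affine invariant. Implicit constants below may depend on $d$ and $C_0$.

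**Lemma 1.1.** *Let $w$ be a weight.*

1. *For $K\ge1$ we have $w(y+A)\lesssim K(\log2K)^Cw(y+KA)$. In particular $w_A(y')\lesssim(1+\|y-y'\|_A)^2w_A(y)$.*
2. *If $A\subset CB$ and the spectrum of $F$ lies in a translate of $CB^\circ$, then*
$$\int w_A|F|^2\lesssim\log^C\Big(2+\frac{|B|}{|A|}\Big)\int w_B|F|^2.$$
3. *For $y_0\in\mathbb R^d$ and a unit vector $\mathbf e$, the formula $\tilde w(y+A)=w(y_0+y+A+D)$ defines a weight on $\mathbf e^\perp$, with constant depending only on $d$ and $C_0$.*

*Proof.* On $y+\frac12A$ we have $w_A\ge w(y+\frac32A)$. So (1.2) gives $w(y+\frac32A)\lesssim w(y+2A)$. Hence dilating a body by a bounded factor changes $w$ by a bounded factor.

Let $y'\in y+KA$ and $B=A+[-1,1](y'-y)$, so that $|B|\lesssim K|A|$. By (1.2) and (1.1),
$$K^{-1}w(y+A)\lesssim(\log2K)^Cw(y+B)\le(\log2K)^Cw(y'+A).$$
Averaging over $y'$ and using (1.2) again proves part 1.

In part 2 we have $|F|^2\lesssim|F|^2*k$ for an $L^1$ normalized kernel $k$ decaying rapidly off $B$. Apply (1.2) on translates of $CB$ and sum using part 1.

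For part 3, let $A\subset B$ be bodies in $\mathbf e^\perp$. Unit translations change $w_{A+D}$ by a bounded factor. Its average over a translate of $B$ is therefore dominated by its average over the corresponding translate of $B+D$. Also $|B+D|/|A+D|\lesssim|B|/|A|$, since $O(|B|/|A|)$ translates of $A$ cover $B$. Now use (1.2). ∎

For $v\in\mathbb R^n$ let $T_v=D+[-R,R](1,v)$.

**Lemma 1.2.** *Let $R\ge2$, let $\mathcal Y$ be a $1$-separated subset of a cube of side $R$, and let $h\ge0$ satisfy $\sum_{\mathcal Y}h^d=1$. There is a weight $w$, with constant depending only on $d$, such that*

1. *$w_D\gtrsim h$ on $\mathcal Y$;*
2. *$\|(w_D-R^{-7})_+\|_d\lesssim\log R$;*
3. *the function $W(v)=\sup_yw(y+T_v)$ satisfies $\|W\|_{L^d([-2,2]^n)}\lesssim R^{-1}(\log R)^C$.*

We recall what we need from [A1] and [A2]. The quaternionic Hessian $\mathcal Hu$ of a real function on $\mathbb H^d$ is a hyperhermitian matrix. Its quadratic form at a unit vector is the Laplacian of $u$ along the quaternionic line in that direction. One calls $u$ plurisubharmonic (psh) if $\mathcal Hu\ge0$. The Moore determinant $\det$ is the product of the $d$ eigenvalues. It is a polynomial of degree $d$, and we write $\det(\cdot,\dots,\cdot)$ for its polarization.

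(a) The polarization is nonnegative on nonnegative matrices [A1].

(b) For smooth $u_2,\dots,u_d$, the operator $Lu=\det(\mathcal Hu,\mathcal Hu_2,\dots,\mathcal Hu_d)$ is formally self-adjoint [A1].

(c) Let $u,u'$ be smooth and psh on a closed ball, with $\det\mathcal Hu\ge\det\mathcal Hu'$. If $u\le u'$ on the boundary, then $u\le u'$ inside [A1].

(d) If $f$ is smooth and positive on a closed Euclidean ball, there is a psh solution of $\det\mathcal Hu=f$, smooth on the closed ball and zero on its boundary [A2].

*Proof of Lemma 1.2.* Center the cube at $0$. Write points of $\mathbb H^d$ as $x^0+ix^1+jx^2+kx^3$ with $x^l\in\mathbb R^d$, and put $X=(x^0,x^1,x^2)$. Fix $0\le\beta\in C_c^\infty(\mathbb R^{3d})$ equal to $1$ for $|X|\le3$, and let
$$f=\sum_{y\in\mathcal Y}h(y)^d\beta(X-(y,0,0))+(1+|X|^2)^{-3d}.$$
This function is independent of $x^3$, and $\int f\,dX\lesssim1$. Let $-U_r$ be the solution given by (d) on the ball of radius $r$ about $0$.

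We first bound $U_r$ from above. Put $b=1+|X|^2$. Along any quaternionic line we have $\Delta b=6$ and $|\nabla b|^2\le4(b-1)$. Therefore $\mathcal H(-b^{-1/2})\ge3b^{-5/2}$, and (c) gives
$$0\le U_r\lesssim R^5(1+|X|)^{-1}.\tag{1.3}$$
Also by (c), $U_r$ increases with $r$, and
$$U_{r+|\zeta|}(X,x^3+\zeta)\ge U_r(X,x^3).\tag{1.4}$$
So $U=\lim U_r$ is a function of $X$ alone. It is positive, lower semicontinuous, and superharmonic on quaternionic lines. Since it does not depend on $x^3$, for each real vector $\mathbf e$ the function $U(x^0+\lambda_0\mathbf e,\,x^1+\lambda_1\mathbf e,\,x^2+\lambda_2\mathbf e)$ is superharmonic in $\lambda\in\mathbb R^3$. Define
$$w(y+A)=\inf\{U(X):X\in(y+A)\times A\times A\}.$$
Then (1.1) is clear.

To prove (1.2), let $u\ge0$ be superharmonic on $\mathbb R^3$ and let $a\le a'$. The average of $|\cdot-Z|^{-1}$ over the box $[-2a',2a']\times[-a,a]^2$ is $\lesssim\log(2a'/a)/(a'+|Z|)$. By the Riesz decomposition, the average of $u$ over this box is
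$$\lesssim\log(2a'/a)\inf_{[-a',a']^3}u.\tag{1.5}$$
Take $y=0$ in (1.2). After a real linear change of variables, John's theorem lets us assume that $A\supset\prod[-a_l,a_l]$ and $B\subset\prod[-a_l',a_l']$, with comparable volumes in both inclusions. The left side of (1.2) is then dominated by the average of $U$ over $\prod_l([-2a_l',2a_l']\times[-a_l,a_l]^2)$. Applying (1.5) in each of the $d$ triples of variables proves (1.2).

For property 1, use (c) on the ball of radius $3$ about $y\in\mathcal Y$ to compare $-U_r$ with $ch(y)(|\cdot-y|^2-9)$.

For property 2 we integrate by parts, as Błocki [Bl] did in the complex case. Let
$$\psi=\sum_l\log\big(1+(x^1_l)^2+(x^2_l)^2\big).$$
Then $\mathcal H\psi$ is diagonal and positive, and $\det\mathcal H\psi\gtrsim1$ where $|x^1|,|x^2|\le1$. Let $g$ be a smooth function, vanishing below $\frac12R^{-7}$, such that $g^{(d)}$ is nondecreasing and equals $1$ above $R^{-7}$. By (1.3), we have $\psi\le m_0:=C\log R$ on the support of $g(U_r)$.

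Let $0\le l<d$, and form the operator $L$ in (b) from $l$ copies of $-U_r$ and $d-1-l$ copies of $\psi$. Since $g^{(l)}$ is convex, (a) gives $L(g^{(l)}(U_r))\ge g^{(l+1)}(U_r)LU_r$. Since $g^{(l)}(U_r)$ has compact support in the ball, (b) gives
$$\int g^{(l)}(U_r)L\psi=\int(\psi-m_0)L(g^{(l)}(U_r))\le m_0\int g^{(l+1)}(U_r)L(-U_r).$$
Combining these $d$ inequalities,
$$\int g(U_r)\det\mathcal H\psi\le m_0^d\int\det\mathcal H(-U_r)\lesssim r^d(\log R)^d.$$
By (1.4), $U_r(X,x^3)\ge U_{r/2}(X,0)$ when $|x^3|\le r/2$. Dividing by $r^d$ and letting $r\to\infty$, we get
$$\int_{|x^1|,|x^2|\le1}(U-R^{-7})_+^d\,dX\lesssim(\log R)^d,$$
which implies property 2.

Finally, if $|y|\ge R^6$ then $w(y+T_v)\lesssim R^{-1}$ by (1.3). If $|y|\le R^6$ and $R^7\le s\le2R^7$, then $y+CR^6T_v$ contains $(s,sv)+D$. By Lemma 1.1,
$$W(v)\lesssim R^6(\log R)^Cw_D(s,sv)+R^{-1}.$$
Raise this to the power $d$ and integrate against $s^n\,ds\,dv$. Property 3 then follows from property 2. ∎

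## 2. A property of trees of directions

In this section and the next, points of $\mathbb R^d$ are written $(t,x)$ with $x\in\mathbb R^n$, and $v\in\mathbb R^n$ stands for the direction $(1,v)$. Let $e_0=0$ and let $e_1,\dots,e_n$ be the standard basis. A *slab* in $\mathbb R^n$ is the region between two parallel hyperplanes.

*Definition.* Let $0<\eta<1$. An *$(m,\eta)$-tree* is a family of invertible affine maps $a_u(v)=v_u+G_uv$ of $\mathbb R^n$, indexed by the words $u$ of length at most $m$ in the letters $0,\dots,n$, such that $a_u^{-1}a_{ui}$ maps $2D$ into $e_i+\eta D$. Its *leaves* are the $N=d^m$ points $v_u$ with $u$ of length $m$. Its *size* is the largest of the numbers $|v_u|$, $\|G_u\|$, $\|G_u^{-1}\|$.

It follows that, for any leaf $v$ descending from $u$,
$$\|G_u^{-1}G_{ui}\|\le\eta,\qquad|G_u^{-1}(v_{ui}-v_u)-e_i|\le\eta,\qquad|G_u^{-1}(v-v_u)|\le2.\tag{2.1}$$

**Lemma 2.1.** *Let $K$ be large depending on $\varepsilon,m,\eta$. Any finite set $S\subset[-1,1]^n$ either is covered by $K^\varepsilon$ slabs of width $3/K$, or contains the leaves of an $(m,\eta)$-tree of size at most $K^2$.*

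*Proof.* Pass to a maximal $1/K$-separated subset. Repeatedly remove a slab of width $1/K$ containing at least a fraction $K^{-\varepsilon/2}$ of the remaining points. If this exhausts the set, it does so in $O(K^{\varepsilon/2}\log K)$ steps, and the first alternative holds. Otherwise we reach a nonempty set $S_\emptyset$ for which there is no such slab.

Call a set *spread* if no slab of width $1/K$ contains a fraction $K^{-\varepsilon/4}$ of it. Let $\beta=\varepsilon/(8n(m+1))$ and $\eta'\ll\eta$. We claim that for each spread set $S'$ there are subsets $S'_0,\dots,S_n'$ and an affine map $a$ with
$$a(e_i)\in S_i'\subset a(e_i+\eta'D),\qquad|S_i'|\gtrsim K^{-n\beta}|S'|,$$
such that $a^{-1}$ has Lipschitz constant $O(K)$. The constants here do not depend on $K$.

Among ellipsoids with all semiaxes at least $1/K$, choose $E$ maximizing $|S'\cap E|/|E|^\beta$ up to a factor $2$. Then $|S'\cap E|\gtrsim K^{-n\beta}|S'|$. Since $S'$ is spread, the shortest axis of $E$ is $\gtrsim K^{\varepsilon/8-1}$.

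Use coordinates in which $E=D$, and fix a small $\delta$. The intersection of $E$ with a slab of width $\delta$ lies in an ellipsoid of volume $O(\delta|E|)$ which contains a translate of $\delta E$. For large $K$ this is an allowed competitor. So the slab contains at most a fraction $2(C\delta)^\beta<\frac12$ of $S'\cap E$.

Cut $E$ into cubes of side much less than $\eta'\delta^n$. Discard those containing less than a fraction $c$ of $S'\cap E$, with $c$ so small that half the points remain. Among the remaining points we can choose $n+1$ in succession, each at distance at least $\delta/2$ from the affine span of the previous ones. Take these as the points $a(e_i)$, and let $S_i'$ consist of the points in the corresponding cube. This proves the claim.

Apply the claim to $S_\emptyset$, and then recursively to each $S_u$, to obtain $a_u$ and the sets $S_{ui}$. For words of length at most $m$ we have $|S_u|\gtrsim K^{-\varepsilon/8}|S_\emptyset|$, so these sets are spread. The maps $a_u$ form the required tree. ∎

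Let $Q$ be a cube of integer side $\rho$, divided into unit cubes $Q'$. A *$v$-column* is the set of those $Q'$ whose centers $(t,x)$ have a given value of the integer part of $x-tv$.

**Lemma 2.2.** *Given $\varepsilon$ and $C_0$, there are $m$ and $\eta$ with the following property. Let $v$ run over the leaves of an $(m,\eta)$-tree, and let $b_v(Q')\ge0$. Then for every weight with constant $C_0$,*
$$\sum_{Q'}w(Q')\prod_vb_v(Q')^{\frac1N}\le C\rho^{1+\varepsilon}w(Q)\prod_v\Big(\sum_{v\text{-columns }\ell}\ \max_{Q'\in\ell}b_v(Q')\Big)^{\frac1N}.\tag{2.2}$$
*The constant depends only on $d$, $\varepsilon$, $C_0$ and a bound for the size of the tree.*

*Remarks.* 1. For $d$ transverse directions and $w=1$, (2.2) follows from the Loomis–Whitney inequality. For general weights $d$ directions are not enough. One sees this from the weight $\inf_{y+A}(1+|x_1|)^{-1}$, with $d-1$ of the directions lying in the hyperplane $x_1=0$.

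2. The proof uses local entropy averages in the manner of [HS]. The appearance of trees is related to Bateman's theorem [Ba], and the conclusion to Orponen's work on projections [Or].

*Proof.* It suffices to obtain the exponent $1+4\varepsilon$. Choose $Q'$ at random, with probability proportional to its term on the left of (2.2). Let $Y=(t,x)$ be its center and $\ell_v$ its $v$-column. The logarithm of the left side equals
$$H(Y)+\mathbb E\log w(Q')+\frac1N\sum_v\mathbb E\log b_v(Q').$$
By Jensen's inequality, $\mathbb E\log b_v\le\log(\sum_\ell\max_\ell b_v)-H(\ell_v)$. Since $t$ and $\ell_v$ determine $Y$, we have to prove that
$$\mathbb E\log\frac{w(Q')}{w(Q)}\le(1+4\varepsilon)\log\rho-\frac1N\sum_vH(t\mid\ell_v)+C.\tag{2.3}$$

We choose large parameters in the order $L,L',m,\Lambda,1/\eta$, with $L$ dividing $L'$. Let $s$ run over the powers of $L$ in $[s_0,\rho]$, where $s_0$ is large compared with the size of the tree. Let $J_s$ be the $L$-adic interval of length $s$ containing $t$. For each word $u$ put
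$$x_u=G_u^{-1}(x-tv_u),\qquad P_{u,s}=\{|t|\le s,\ |x_u|_\infty\le Ls\},\qquad\Phi_{u,s}(y)=\log\frac{w(y+P_{u,s/L})}{w(y+P_{u,s})}.$$
Lemma 1.1 gives $0\le\Phi_{u,s}\le(1+\varepsilon)\log L$. By telescoping, for every $u$ and $v$,
$$\log\frac{w(Q')}{w(Q)}\le\sum_s\Phi_{u,s}(Y)+C,\qquad H(t\mid\ell_v)\le\sum_sH(J_{s/L}\mid J_s,\ell_v)+C.\tag{2.4}$$

Fix $s$. For each $u$ choose a grid of cubes of side $\Lambda s$ such that $x_u$ is within $3s$ of a wall with probability $O(1/\Lambda)$. Let $Z_u$ be the cube containing $x_u$. Let $\mathcal F_u$ be generated by $J_s$ and the $Z_{u'}$, where $u'$ runs over the initial segments of $u$, including $u$. Let $T$ be the grid interval of length $s/L'$ containing $t$.

If $v$ descends from $u$, then by (2.1) the pair $(J_s,\ell_v)$ determines each of these $x_{u'}$ to within $3s$. So it determines $\mathcal F_u$, except on values of the pair of total probability $O(m/\Lambda)$. Hence
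$$H(J_{s/L}\mid J_s,\ell_v)\le H(J_{s/L}\mid\mathcal F_u)+\varepsilon\log L.\tag{2.5}$$

Now choose a leaf uniformly at random, and let $u$ be a uniformly chosen one of its $m$ proper ancestors. Along each branch the entropies $H(T\mid\mathcal F_u)$ decrease, and they lie between $0$ and $\log L'$. Therefore
$$\operatorname*{average}_u\ \sum_{i=0}^nI(T;Z_{ui}\mid\mathcal F_u)\le\frac{d\log L'}m.\tag{2.6}$$

*Claim.* For each $u$ of length less than $m$,
$$\mathbb E\Phi_{u,s}(Y)\le(1+2\varepsilon)\log L-H(J_{s/L}\mid\mathcal F_u)+C_L\Big(\frac1{L'}+\eta\Lambda+\sum_iI(T;Z_{ui}\mid\mathcal F_u)^{\frac12}\Big),\tag{2.7}$$
where $C_L$ does not depend on the later parameters.

By (2.6) and the order of the parameters, the last term has average at most $1$. Averaging (2.7) over $u$, using (2.5), and summing over $s$ by means of (2.4) then gives (2.3).

It remains to prove the claim. By concavity of the square root we may condition on an atom of $\mathcal F_u$, and we do so without changing notation. Write $J=J_{s/L}$ and $\Phi=\Phi_{u,s}$. If $H(J)\le\varepsilon\log L$, then (2.7) follows from the pointwise bound for $\Phi$. So assume $H(J)>\varepsilon\log L$.

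Use the coordinates $\theta=(t-\inf J_s)/s\in[0,1]$ and $z=x_u/s$. In these coordinates
$$P_{u,s}=[-1,1]\times[-L,L]^n=:P,\qquad P_{u,s/L}=P/L.$$
Let $\theta_T$ and $\theta_J$ be the centers of $T$ and $J$. By (2.1), $Z_{ui}$ determines $z-\theta e_i$ to within $O(\eta\Lambda)$. So there is a function $z_i$ of $Z_{ui}$ with
$$|z-\theta_Te_i-z_i|\lesssim1/L'+\eta\Lambda.$$
Add to $z$ and to each $z_i$ an independent variable, uniform on the unit cube. Let $g_T$ be the resulting density for $z$ conditional on $T$, and let $g^i$ be the resulting unconditional density for $z_i$. By Pinsker's inequality,
$$\mathbb E\|g_T-g^i(\cdot-\theta_Te_i)\|_1\lesssim\delta:=\frac1{L'}+\eta\Lambda+\sum_lI(T;Z_{ul})^{\frac12}.\tag{2.8}$$
In particular $g_T$ is close to $g:=g^0$ on average. Substitute this back into (2.8), and let $T'$ be an independent copy of $T$. The triangle inequality gives
$$\mathbb E\sum_i\|g(\cdot+(\theta_T-\theta_{T'})e_i)-g\|_1\lesssim\delta.$$

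We have $|\theta_T-\theta_{T'}|\ge1/L$ with probability at least $\varepsilon/2$. Indeed, otherwise $J$ would take at most three values outside an event of probability $\varepsilon/2$, and then $H(J)\le\log6+\frac\varepsilon2\log L$. So there is $h\in[1/L,1]$ such that translation by each $he_i$ changes $g$ by $O(\delta/\varepsilon)$ in $L^1$. Consequently translation by any $\gamma\in\Gamma:=h\mathbb Z^n\cap[-L,L]^n$ changes $g$ by at most $C_L\delta$.

Translation by an element of $P/L$ changes $\Phi$ by $O(1)$, and $0\le\Phi\le2\log L$. Therefore
$$\mathbb E\Phi(Y)\le\int g(z)\ \mathbb E\operatorname*{average}_{\gamma\in\Gamma}\Phi(\theta_J,z+\gamma)\,dz+C+C_L\delta.$$
Fix $z$. The denominators in $\Phi(\theta_J,z+\gamma)$ are all comparable to $w((0,z)+P)$. Jensen's inequality gives
$$\mathbb E\operatorname*{average}_\gamma\Phi(\theta_J,z+\gamma)\le\log\Big(\sum_J\operatorname*{average}_\gamma\frac{w((\theta_J,z+\gamma)+P/L)}{w((0,z)+P)}\Big)-H(J)+C.$$
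The numerators are roughly constant on the cells $J\times(z+\gamma+[0,h]^n)$. So (1.2) bounds the expression in parentheses by $CL(\log L)^C$. This proves (2.7) when $L$ is large. ∎

## 3. A multilinear estimate

We now iterate Lemma 2.2 over scales, as is done for the unweighted multilinear estimates in [BCT] and [G]. Fix $\varepsilon$ and $C_0$, take $m,\eta$ from Lemma 2.2, and let $K$ be a positive integer.

**Lemma 3.1.** *Let $\rho$ be an integer, large depending on these parameters and on $C_1$, and let $R=K\rho^l$. Let $v$ run over the leaves of an $(m,\eta)$-tree of size at most $K^2$, all lying in $[-1,1]^n$. Suppose that $F_v\in L^2$ has spectrum in*
$$\{(\xi_0,\xi):|\xi_0+v\cdot\xi-\phi_v(\xi)|\le C_1/R\},$$
*where $\phi_v$ has Lipschitz constant at most $C_1/\rho$. If a cube $Q$ of side $R$ is divided into cubes $Q'$ of side $K$, then*
$$\sum_{Q'}w(Q')\prod_v\|\chi_{Q'}F_v\|_2^{2/N}\le R^{2\varepsilon}w(Q)\prod_v\|\chi_QF_v\|_2^{2/N}.$$

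*Proof.* It suffices to prove the inequality with constant $\rho^{2\varepsilon}$ when $Q$ has side $r\le R$ and the $Q'$ have side $r'=r/\rho$. By Lemma 2.2, rescaled, this follows for large $\rho$ from
$$\sum_\ell\max_{Q'\in\ell}\|\chi_{Q'}F_v\|_2^2\lesssim\rho^{-1}\|\chi_QF_v\|_2^2.\tag{3.1}$$

Put $G=\chi_QF_v$ and use the coordinates $t$ and $z=x-tv$. Let $\Delta$ run over the grid cubes of side $r'$ in $\mathbb R^n$; these index the columns. The spectrum of $\chi_\Delta(z)G(t,z)$ lies within vertical distance $O(1/r+1/(\rho r'))=O(1/r)$ of the graph of $\phi_v$. By Cauchy–Schwarz in the first frequency variable and Plancherel's theorem,
$$\sum_\Delta\sup_t\int_\Delta|G(t,z)|^2dz\lesssim r^{-1}\sum_\Delta\|\chi_\Delta G\|_2^2\lesssim r^{-1}\|G\|_2^2.$$
The decay of $\chi$ then gives
$$\sum_\ell\max_{Q'\in\ell}\|\chi_{Q'}G\|_2^2\lesssim(r'/r)\|G\|_2^2.$$
Since $\chi_{Q'}\lesssim\chi_Q(\chi_{Q'}+\rho^{-10d})$ and there are $O(\rho^n)$ columns, (3.1) follows. ∎

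## 4. Main lemma

Let $\Omega$ be bounded, open and convex, and let $\ell$ range over the affine functions positive on $\Omega$. For $p,p'\in\Omega$ put
$$M(p)=\{h:p\pm h\in\overline\Omega\}=\{h:|\nabla\ell\cdot h|\le\ell(p)\text{ for all }\ell\},\qquad d_\Omega(p,p')=\sup_\ell\Big|\log\frac{\ell(p)}{\ell(p')}\Big|.$$
The set $p+M(p)$ is the Macbeath region of $p$, and $d_\Omega$ is Thompson's metric. If $\Omega$ is the unit ball and $p$ is at distance $\delta$ from the boundary, then $M(p)$ is essentially the usual $\delta^{1/2}\times\dots\times\delta^{1/2}\times\delta$ box.

The following facts are immediate from the definitions.

- The ball of radius $r$ about $p$ lies between $p+(1-e^{-r})M(p)$ and $p+(e^r-1)M(p)$. For $p'$ in this ball, $M(p')\subset e^rM(p)$. By comparing volumes, the ball contains $O_r(1)$ points of any $1$-separated set.
- We have $d_\Omega(p,p')\le r$ exactly when $p+\frac{p'-p}{1-e^{-r}}$ and $p'+\frac{p-p'}{1-e^{-r}}$ lie in $\overline\Omega$. Hence the metric of an intersection is the maximum of the two metrics.
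- Enlarging $\Omega$, or projecting it linearly, does not increase distances, and maps Macbeath regions into Macbeath regions.

An *$r$-family* in $\Omega$ is a finite $1$-separated set $\{p_j\}$, together with functions $F_j\in L^2$ whose spectra lie within distance $r$ of $p_j$. Both conditions refer to $d_\Omega$.

**Lemma 4.1.** *Let $\{F_j\}$ be an $r$-family. Let $B$ be a body which contains every $M(p_j)$ and has a translate containing every $p_j$. Then for any weight and any $\alpha>0$,*
$$\int w_{B^\circ}\Big|\sum_jF_j\Big|^2\le C\sum_j\Big(\frac{|B|}{|M(p_j)|}\Big)^\alpha\int w_{M(p_j)^\circ}|F_j|^2,\tag{4.1}$$
*where $C$ depends only on $d,r,\alpha$ and $C_0$.*

Fix $d$ and $C_0$. Let $\mathcal A(\alpha,V)$ be the best constant in (4.1) in the special case where $r=1$, $B=\overline\Omega-\overline\Omega$, and all the ratios $V_j=|B|/|M(p_j)|$ are at most $V$. Call $\alpha$ *admissible* if $\sup_V\mathcal A(\alpha,V)<\infty$.

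**Lemma 4.2.** *Let $\alpha>0$.*

1. *For a $1$-family with $|\Omega-\Omega|\le V|M(p_j)|$, (4.1) holds for every $B$ as in Lemma 4.1, with constant $C_\alpha\mathcal A(\alpha,V)$.*
2. *If $\alpha$ is admissible, then Lemma 4.1 holds for this $\alpha$.*

*Proof.* Suppose all $p_j\in p+B$, and replace $\Omega$ by $\Omega'=\Omega\cap\operatorname{int}(p+10B)$. The sets $M(p_j)$ do not change. The spectra lie in $p+3B$, which has diameter less than $1$ in the metric of $p+10B$. So we still have a $1$-family. Put $B'=\overline{\Omega'}-\overline{\Omega'}\subset20B$. By Lemma 1.1 we can pass from $w_{B^\circ}$ to $w_{B'^\circ}$ at the cost of a factor $\log^C(2+|B|/|B'|)\lesssim_\alpha(|B|/|B'|)^\alpha$. This proves part 1.

For part 2, use a smooth partition of unity to split each $F_j$ into $O_r(1)$ functions, each with spectrum in a ball of radius $1$. The corresponding kernels decay rapidly off $M(p_j)^\circ$. By Lemma 1.1 they act boundedly on $L^2(w_{M(p_j)^\circ})$. The new functions form $O_r(1)$ $1$-families, to which we apply part 1 with $C_rB$ in place of $B$. ∎

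*Proof of Lemma 4.1.* We must show that every $\alpha>0$ is admissible. The sets $p_j+\frac13M(p_j)$ are disjoint, so $O(V)$ of the points have $V_j\le V$. Cauchy–Schwarz with the factors $V_j^{\pm3/2}$, together with part 2 of Lemma 1.1, shows that $\alpha=2$ is admissible. In particular $\mathcal A(\alpha,V)$ is always finite. When $d=1$, only $O(1)$ of the $V_j$ lie in each dyadic interval, and the same argument works for every $\alpha>0$.

Now let $d\ge2$, and assume the lemma in dimension $d-1$ for all values of $C_0$. It suffices to show that if $\alpha$ is admissible, then so is $\alpha'=(1-\frac1{2d})\alpha$. Put $\varepsilon=\alpha/100$ and take $m,\eta$ from Lemma 2.2. We then choose, in this order, a large $K$, a number $\rho\ge K$ as in Lemma 3.1, a small $c$, and a large $R=K\rho^l$.

By John's theorem we may assume $D\subset\overline\Omega\subset dD$. Take a $1$-family with all $V_j\le V$, and write
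$$\mathcal A=\mathcal A(\alpha',V),\qquad\Sigma=\sum_j|M(p_j)|^{-\alpha'}\int w_{M(p_j)^\circ}|F_j|^2.$$
For a set $\mathcal G$ of indices, let $F_{\mathcal G}$ and $\Sigma_{\mathcal G}$ be the corresponding partial sums. We have to estimate $\int w_D|\sum F_j|^2$ in terms of $\Sigma$.

There are $O_R(1)$ points $p_j$ at Euclidean distance at least $1/R$ from $\partial\Omega$. They contribute at most $C_R\Sigma$, and we discard them. For each remaining $j$ there is an affine function $\ell_j$, positive on $\Omega$, with $|\nabla\ell_j|\approx1$ and $\ell_j(p_j)\lesssim1/R$. The same bound then holds on the spectrum of $F_j$. After splitting into $2d$ classes and permuting and reflecting the axes, we may assume that $\nabla\ell_j=(1,v_j)$ with $v_j\in[-1,1]^n$.

*Grouping.* For $S=K$ or $S=R$, let $\Omega_S=\Omega+S^{-1}D$, with Macbeath regions $M_S$. Choose a maximal subset of $\{p_j\}$ which is $1$-separated in $\Omega_S$. Assign each $j$ to a point $p_\tau$ of this subset within distance $1$ of $p_j$. We call the resulting index sets $\tau$ the *$S$-groups*. Put $M_\tau=M_S(p_\tau)$. Then
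$$S^{-1}D\subset M_\tau,\qquad|M_\tau|\lesssim S^{-1}.\tag{4.2}$$
For any $\mathcal G\subset\tau$, Lemma 4.2 with $B=3M_\tau$ gives
$$\int w_{M_\tau^\circ}|F_{\mathcal G}|^2\lesssim\mathcal A|M_\tau|^{\alpha'}\Sigma_{\mathcal G}.\tag{4.3}$$

If $Q$ is a cube of side $S$, then $\chi_QF_{\mathcal G}$ has spectrum within distance $3$ of $p_\tau$ in $\Omega_S$. These balls have bounded overlap. Moreover, summing over a grid of such cubes, $\sum_Qw(Q)\chi_Q^2\lesssim w_{SD}\le w_{M_\tau^\circ}$. So for an arbitrary index set $\mathcal G$, Plancherel's theorem and (4.3) give
$$\sum_{Q\text{ of side }S}w(Q)\|\chi_QF_{\mathcal G}\|_2^2\lesssim\mathcal AS^{-\alpha'}\Sigma.\tag{4.4}$$

From now on $\tau$ denotes a $K$-group and $Q$ a grid cube of side $K$. Divide $[-1,1]^n$ into cubes of side $1/\rho$ with centers $v$. Let $F_{\tau,v}$ be the sum of the $F_j$ with $j\in\tau$ and $v_j$ in the cube centered at $v$. Put
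$$b(Q)=\max_{\tau,v}\|\chi_QF_{\tau,v}\|_2^2.$$
Call $(\tau,v)$ *significant* for $Q$ if $\|\chi_QF_{\tau,v}\|_2^2\ge cb(Q)$. Call $Q$ *broad* if the points $v$ occurring in significant pairs include the leaves of an $(m,\eta)$-tree of size at most $K^2$, and *narrow* otherwise.

*Broad cubes.* If $Q$ is broad, then for such a tree and suitable groups $\tau(v)$,
$$\int_Qw_D\Big|\sum F_j\Big|^2\le C_{K,\rho}w(Q)b(Q)\le c^{-1}C_{K,\rho}w(Q)\prod_v\|\chi_QF_{\tau(v),v}\|_2^{2/N}.$$
There are $O_{K,\rho}(1)$ choices of the leaves and the groups.

On the spectrum of $F_{\tau,v}$ we have $0<\min\ell_j\lesssim1/R$, the minimum being over the indices which occur in $F_{\tau,v}$. This minimum has the form $\xi_0+v\cdot\xi-\phi_v(\xi)$, where $\phi_v$ has Lipschitz constant $O(1/\rho)$. So Lemma 3.1 applies. Together with (4.4) for $S=R$, it shows that the broad cubes contribute at most
$$c^{-1}C_{K,\rho}R^{2\varepsilon-\alpha'}\mathcal A\Sigma.\tag{4.5}$$

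*Narrow cubes.* The groups which occur in no significant pair contribute at most $cC_{K,\rho}w(Q)b(Q)$ on $Q$. By (4.4) for $S=K$, the sum of these terms over $Q$ is at most
$$cC_{K,\rho}\mathcal A\Sigma.\tag{4.6}$$

By Lemma 2.1 the other groups fall into at most $K^\varepsilon$ classes, one for each slab. For each class there is a unit vector $\mathbf e$ such that every $\tau$ in the class contains an index $j$ with $|\mathbf e\cdot\nabla\ell_j|\lesssim1/K$.

Fix a class. Let $\pi$ be the orthogonal projection onto $\mathbf e^\perp$, and put $G_\tau=\chi_QF_\tau$. Group the points $\pi p_\tau$ as before, now using the metric of $\pi\Omega_K$. This gives collections $\sigma$ of groups $\tau$. Let $M_\sigma'\subset\mathbf e^\perp$ be the Macbeath region in $\pi\Omega_K$ of the center of $\sigma$.

For an index $j$ as above, the restriction of $\ell_j+C/K$ to $\mathbf e^\perp$ is positive on $\pi\Omega_K$, has gradient of size about $1$, and is $O(1/K)$ at $\pi p_j$. Since $\pi p_j$ is within distance $2$ of the center of $\sigma$,
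$$K^{-n}\lesssim|M'_\sigma|\lesssim K^{-1}.$$
Let $B_\sigma=C(M'_\sigma+[-1,1]\mathbf e)$. Then $|B_\sigma|\lesssim1/K$, and $B_\sigma^\circ$ is comparable to $M_\sigma'^\circ+D$, where the last polar is taken in $\mathbf e^\perp$.

On each hyperplane parallel to $\mathbf e^\perp$, the functions $G_\sigma=\sum_{\tau\in\sigma}G_\tau$ form a $4$-family in $\pi\Omega_K$. Apply the $(d-1)$-dimensional lemma with exponent $\varepsilon/d$ and with the weight from part 3 of Lemma 1.1. Integrating over the hyperplanes gives
$$\int w_D\Big|\sum_\tau G_\tau\Big|^2\lesssim K^\varepsilon\sum_\sigma\int w_{B_\sigma^\circ}|G_\sigma|^2.$$

The $G_\tau$ with $\tau\in\sigma$ form a $3$-family in $\Omega_K$, and $B_\sigma$ satisfies the hypotheses of Lemma 4.1 for this family. Since $\alpha$ is admissible, the right side is
$$\lesssim K^{\varepsilon-\alpha}\sum_\tau|M_\tau|^{-\alpha}\int w_{M_\tau^\circ}\chi_Q^2|F_\tau|^2.$$
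Summing over the classes costs another factor $K^\varepsilon$. Now sum over $Q$ and use (4.3). By (4.2) we have $|M_\tau|^{\alpha'-\alpha}\lesssim K^{\alpha/2}$, so the total is at most
$$CK^{2\varepsilon-\alpha/2}\mathcal A\Sigma,\tag{4.7}$$
with $C$ independent of $K$.

Adding (4.5), (4.6) and (4.7), we find that
$$\mathcal A\le\big(CK^{2\varepsilon-\alpha/2}+cC_{K,\rho}+c^{-1}C_{K,\rho}R^{2\varepsilon-\alpha'}\big)\mathcal A+C_R.$$
Our order of choosing the parameters lets us make the expression in parentheses less than $\frac12$. Since $\mathcal A$ is finite, $\mathcal A\le2C_R$, independently of $V$. ∎

## 5. Proof of Theorem 1

By affine invariance we may assume $D\subset\overline\Omega\subset dD$. Almost every boundary point has a unique normal. Divide these points into $2d$ sets according to the largest coordinate of the normal and its sign. After permuting and reflecting the axes, each set lies on the graph of a convex function $\phi$ on $\mathbb R^n$, namely the supremum of the affine functions which support $\Omega$ from below and have slopes in $[-2,2]^n$. This graph coincides with $\partial\Omega$ near each point of the set. In graph coordinates,
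$$d\mu=(\det\nabla^2\phi)^{\frac1{d+1}}d\xi,\qquad\xi\in dD.$$

We may also assume that $\phi$ is smooth. Indeed, the Hessians of its mollifications converge to $\nabla^2\phi$ almost everywhere, and their determinants have bounded integrals. So the densities of the corresponding measures converge in $L^1(dD)$. A uniform estimate then passes to the limit, first for bounded $f$ by Fatou's lemma, and then by density.

The map $\nabla\phi$ is injective where $\det\nabla^2\phi>0$, so Hölder's inequality gives
$$\mu(E)\le|E|^{\frac d{d+1}}|\nabla\phi(E)|^{\frac1{d+1}}\lesssim1\qquad(E\subset dD).\tag{5.1}$$
Write $\mathcal Eg(t,x)=\int e^{i(t\phi(\xi)+x\cdot\xi)}g(\xi)\,d\xi$. For a cube $Q$ of side $R$, Plancherel's theorem in $x$ gives
$$\|\chi_Q\mathcal Eg\|_2^2\lesssim R\|g\|_2^2.\tag{5.2}$$

**Lemma 5.1.** *Suppose $E\subset dD$, $\det\nabla^2\phi\ge k>0$ on $E$, and $|g|\le1_E$. If $\mathcal Y$ is a $1$-separated subset of a cube $Q$ of side $R\ge2$, then*
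$$\sum_{y\in\mathcal Y}|\mathcal Eg(y)|^{q_c}\le C_\varepsilon R^{\varepsilon-1}k^{-1/n}\|\chi_Q\mathcal Eg\|_2^2.$$

*Proof.* Let $F=\chi_Q\mathcal Eg$. We use Section 4 for the open $1/R$-neighborhood of the convex hull of the graph over $dD$. Choose a maximal $1$-separated subset $\{p_j\}$ of the spectrum of $F$. Cutting $\hat F$ into disjointly supported pieces gives a $1$-family with
$$\sum F_j=F,\qquad\sum\|F_j\|_2^2=\|F\|_2^2,\qquad|M(p_j)|\gtrsim R^{-d}.$$
Let $E_j$ be the set of $\xi\in E$ for which $(\phi(\xi),\xi)$ is within distance $2$ of $p_j$. These sets have bounded overlap. Since $F_j$ depends only on $g1_{E_j}$, (5.2) gives $\|F_j\|_2^2\lesssim R|E_j|$.

If $\xi\in E_j$ and $v=-\nabla\phi(\xi)$, the tangent plane at $\xi$ shows that $|(1,v)\cdot z|\lesssim1/R$ for $z\in M(p_j)$. Hence $T_v\subset CM(p_j)^\circ$.

Let $h\ge0$ with $\sum_{\mathcal Y}h^d=1$, and take $w$ and $W$ from Lemma 1.2. Put $W_j=\sup w_{M(p_j)^\circ}$, so that $W_j\lesssim W(-\nabla\phi)$ on $E_j$. Then
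$$\sum_jW_j^d\|F_j\|_2^2\lesssim R\int_EW(-\nabla\phi)^d\le\frac Rk\int_{[-2,2]^n}W^d\lesssim k^{-1}R^{1-d}(\log R)^C.$$
Since $F$ has bounded spectrum, $\sum_{\mathcal Y}h|F|^2\lesssim\int w_D|F|^2$. By Lemma 4.1 and Hölder's inequality,
$$\sum_{\mathcal Y}h|F|^2\lesssim R^\varepsilon\sum_jW_j\|F_j\|_2^2\lesssim R^{2\varepsilon}k^{-1/d}\big(R^{-1}\|F\|_2^2\big)^{1/d'}.$$
As $q_c=2d'$, the lemma follows by duality. ∎

We now remove the dependence on $R$ by a variant of Tao's argument [T]. That argument uses decay of the Fourier transform of the surface measure, which can fail here. We recover enough decay by deleting a small set of normal directions.

Let $|f|\le1_E$, let $0<\lambda\lesssim1$, and let $\mathcal Y$ be a finite $1$-separated set on which $|\mathcal E(f\,d\mu)|>\lambda$. Put $P=2+|\mathcal Y|+\lambda^{-1}$. We will show that
$$|\mathcal Y|\le C_\varepsilon P^\varepsilon\lambda^{-q_c}\mu(E).\tag{5.3}$$

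Let $a=P^{-C}$ with $C$ large. Remove from $E$ the points where $\det\nabla^2\phi\notin[a,1/a]$. Remove also the points where $-\nabla\phi$ is within $a$ of a slope $(x-x')/(t-t')$ determined by two points of $\mathcal Y$. By (5.1) the removed set has $\mu$-measure at most $\lambda/2$.

Split the rest into $O(\log P)$ sets according to the dyadic size of $\det\nabla^2\phi$. We obtain a set $E'\subset E$ on which $k\le\det\nabla^2\phi\le2k$, a function $g$ with $|g|\le1_{E'}$, and a subset $\mathcal Y'\subset\mathcal Y$ with $|\mathcal Y'|\gtrsim|\mathcal Y|/\log P$, such that
$$|\mathcal Eg|\gtrsim\lambda k^{-\frac1{d+1}}/\log P\quad\text{on }\mathcal Y'.\tag{5.4}$$

Fix a large integer $m$. Put $R_0=2$ and $R_{i+1}=(PR_i)^{C'}$, with $C'$ large. For each $y\in\mathcal Y'$ there is an $i<m$ such that
$$|\mathcal Y'\cap(y+R_{i+1}D)|\le P^{1/m}|\mathcal Y'\cap(y+R_iD)|.$$
Choose the most frequent $i$. Take a maximal $R_{i+1}$-separated set $\{y_l\}$ among the points with this $i$. The cubes $Q_l$ of side $R=2R_i$ centered at the $y_l$ then contain at least $m^{-1}P^{-1/m}|\mathcal Y'|$ points of $\mathcal Y'$. We claim that
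$$\sum_l\|\chi_{Q_l}\mathcal Eg\|_2^2\lesssim R\|g\|_2^2.\tag{5.5}$$

Choose $\psi=\psi_0(\xi)\psi_1(\nabla\phi(\xi))$ with $0\le\psi\le1$ and $\psi=1$ on $E'$. Here $\psi_0$ is a fixed bump function, $|\nabla\psi_1|\lesssim1/a$, and $\psi$ vanishes where $-\nabla\phi$ is within $a/2$ of one of the slopes. Convexity and the bound on $\nabla\phi$ give
$$\int_{\operatorname{supp}\psi_0}|\nabla^2\phi|\lesssim\int_{\operatorname{supp}\psi_0}\Delta\phi\lesssim1.$$
In particular $\|\nabla\psi\|_1\lesssim1/a$.

Suppose that $l\ne l'$ and that $z=(t,x)$ is within $2R_{i+1}^{1/2}$ of $y_l-y_{l'}$. Then $|x+t\nabla\phi|\gtrsim a|z|$ on the support of $\psi$. One integration by parts gives
$$|\mathcal E\psi(z)|\lesssim a^{-2}R_{i+1}^{-1}.$$
Let $S_lu=\chi_{Q_l}\mathcal E(\psi^{1/2}u)$. The kernel of $S_lS_{l'}^*$ is $\chi_{Q_l}(y)\,\mathcal E\psi(y-y')\,\chi_{Q_{l'}}(y')$. By the last estimate and the decay of $\chi$, its Hilbert–Schmidt norm is $O(1/P)$ when $l\ne l'$, provided $C'$ is large. Also $\|S_l\|^2\lesssim R$ by (5.2). There are at most $P$ values of $l$, so Schur's test proves (5.5).

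Apply Lemma 5.1 on each $Q_l$ and sum, using (5.4) and (5.5). Since $\frac{q_c}{d+1}-\frac1n=\frac1{d+1}$, we obtain
$$|\mathcal Y|\le C_{\varepsilon'}\,mP^{1/m}(\log P)^CR^{\varepsilon'}\lambda^{-q_c}k^{\frac1{d+1}}|E'|.$$
We have $k^{1/(d+1)}|E'|\le\mu(E)$ and $R\le P^{C_m}$. Taking $m$ large and then $\varepsilon'$ small proves (5.3).

From (5.3) we first get $P\lesssim\lambda^{-2q_c}$, and then
$$|\{|\mathcal E(f\,d\mu)|>\lambda\}|\le C_q\lambda^{-q}\mu(E)\qquad\text{for every }q>q_c.$$
Marcinkiewicz interpolation of these restricted weak type estimates gives the theorem for $p=q>q_c$. Interpolation with the trivial $L^1\to L^\infty$ bound, followed by Hölder's inequality and (5.1), gives the remaining exponents. ∎

## 6. Further remarks

The corollary in the introduction follows, by duality and Hölder's inequality, from a mixed norm estimate. We obtain it by Nicola's slicing argument [N].

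**Corollary 1.** *For $p,q$ as in Theorem 1,*
$$\Big\|\int_1^2\!\!\int_{\partial\Omega}e^{is(y\cdot\omega+y_{d+1})}f(\omega,s)\,d\mu(\omega)\,ds\Big\|_{L^q(\mathbb R^{d+1})}\le C\Big(\int_1^2\|f(\cdot,s)\|_{L^p(\mu)}^{q'}ds\Big)^{1/q'},$$
*where $C$ depends only on $d,p,q$ and $|\Omega|$.*

*Proof.* Apply the Hausdorff–Young inequality in $y_{d+1}$. Since $q\ge q'$, Minkowski's inequality moves the $L^q(dy)$ norm inside the integral in $s$. Now use Theorem 1 for each $s$. ∎

The main lemma also gives an unweighted square function estimate at the critical exponent.

**Corollary 2.** *If $\{F_j\}$ is a $1$-family in $\Omega$ and $|M(p_j)|\ge|\Omega|/V$, then*
$$\Big\|\sum F_j\Big\|_{q_c}\le C_{d,\varepsilon}V^\varepsilon\Big\|\Big(\sum|F_j|^2\Big)^{1/2}\Big\|_{q_c}.$$

*Proof.* Normalize $\Omega$ as before. Then $M(p_j)\supset R^{-1}D$ with $R=CV$. For a cube $Q$ of side $R$, the functions $\chi_QF_j$ form a $2$-family. Let $\mathcal Y$ be the intersection of $Q$ with a translate of $\mathbb Z^d$, and take $h$ and $w$ as in Lemma 1.2. By Lemma 4.1 and property 2 of Lemma 1.2,
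$$\sum_{\mathcal Y}h\Big|\sum F_j\Big|^2\lesssim V^\varepsilon\int w_D\chi_Q^2\sum|F_j|^2\lesssim V^{2\varepsilon}\Big\|\chi_Q\sum|F_j|^2\Big\|_{d'}.$$
Take the supremum over $h$ and raise to the power $d'$. Then average over the translates of the lattice and sum over $Q$. ∎

*Further remarks.* 1. We have not proved the estimate on the line $q=\frac{d+1}{d-1}p'$, where the factor involving $|\Omega|$ would disappear. Our losses are measured by the volume ratios $|\Omega|/|M(p_j)|$, and these can be arbitrarily large even when there are few pieces.

2. Convexity is essential in Lemma 4.1. For a surface containing a line, the analogous square function estimate with the usual caps is false. The argument therefore says nothing about surfaces whose principal curvatures have different signs.
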